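\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tU}{\widetilde{\cU}}
\newcommand{\Nm}{\operatorname{Nm}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[The congruence kernel for triality groups]{Centrality of the congruence kernel for triality groups and for unitary groups in three variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an absolutely almost simple simply connected group over a number field $K$, and let $S$ be a finite set of places containing the archimedean ones. We show that the $S$-congruence kernel of $G$ is central, hence finite, if $G$ has type $D_4$ (triality forms included) or $E_6$ and is quasi-split at some place of $S$. We prove the same for the special unitary group of a ternary hermitian form over a quadratic extension in which a place of $S$ splits. Together with earlier results, this establishes Serre's conjecture on the finiteness of the congruence kernel for all groups not of type $A$ over every number field that is not totally real.
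\end{abstract}

\maketitle

\section{Introduction}\label{S:I}

Let $G$ be an absolutely almost simple simply connected algebraic group over a number field $K$. Let $S$ be a finite set of places of $K$ containing the archimedean ones, and let $\cO_S$ be the ring of $S$-integers. This paper deals with the congruence subgroup problem for $\Gamma = G(\cO_S)$ in several cases where $G$ is $K$-anisotropic. The principal one is that of the triality forms ${}^{3}D_4$ and ${}^{6}D_4$.

We first recall the setting (see \cite{PR2}). The finite index subgroups of $\Gamma$ and the congruence subgroups of $\Gamma$ define two group topologies on $G(K)$, with completions $\hG$ and $\overline{G}$. Suppose that $\mathrm{rk}_S\, G := \sum_{v \in S} \mathrm{rk}_{K_v} G$ is positive. Strong approximation then identifies $\overline{G}$ with the group $G(\A_S)$ of $S$-adeles, and there is an exact sequence
$$
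1 \to C \longrightarrow \hG \stackrel{\pi}{\longrightarrow} G(\A_S) \to 1 .
$$
The profinite group $C = C^S(G)$ is the {\it congruence kernel}. It is trivial exactly when every subgroup of finite index in $\Gamma$ contains a congruence subgroup. Serre \cite{Se} conjectured that $C$ is finite if $\mathrm{rk}_S\, G \geq 2$ and $G$ is isotropic at the nonarchimedean places of $S$. The difficulty is to show that $C$ is {\it central} in $\hG$. Once this is known, $C$ is finite, and it is dual to the metaplectic kernel $M(S,G)$ computed in \cite{PR1} as soon as $G(K)$ is perfect.

\vskip2mm

\noindent {\bf Main Theorem.} {\it Assume that there is a place $v_* \in S$ for which one of the following holds:

\noindent {\rm (a)} $G$ is of type $D_4$ or $E_6$, inner or outer, and is quasi-split over $K_{v_*}$;

\noindent {\rm (b)} $G = SU_3(h)$, where $h$ is a nondegenerate hermitian form in three variables over a quadratic extension $L/K$ in which $v_*$ splits.

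\noindent Then $C^S(G)$ is central and finite. If $G$ is $K$-anisotropic, then $C^S(G)$ has order at most $2$, and it is trivial unless $v_*$ is complex.}

\vskip2mm

No assumption is made on the Tits algebras of $G$, and $S$ may consist of the archimedean places only. The hypothesis on $v_*$ is automatic if $v_*$ is complex.

For $K$-isotropic groups, Serre's conjecture is a theorem of Raghunathan \cite{Ra1}, \cite{Ra2}, which extends the work of Bass--Milnor--Serre, Matsumoto and Serre on split groups. The first anisotropic groups, the spinor groups of quadratic forms, were treated by Kneser \cite{Kn}. A.~Rapinchuk and Tomanov developed his method to cover the types $B_n$ and $C_n$ $(n \geq 2)$, $D_n$ $(n \geq 5)$, $E_7$, $E_8$, $F_4$, $G_2$, and the groups $SU_m(h)$ over a quadratic extension with $m \geq 4$ (see \cite{To} and the survey \cite{PR2}). The anisotropic triality forms, the anisotropic forms of $E_6$ and the groups $SU_3(h)$ are not reached by these arguments. The results of \cite{PR3} and \cite{R} apply to all types, but need $S$ to have positive density. Combining the Main Theorem with the known cases, we obtain the following.

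\vskip2mm

\noindent {\bf Corollary.} {\it Let $G$ be of any type other than $A$. If $K$ is not totally real, then $C^S(G)$ is finite for every $S$. For arbitrary $K$, it is finite whenever $G$ is quasi-split at some place of $S$.}

\vskip2mm

By Margulis' arithmeticity theorem, this applies to every lattice in a complex simple Lie group not of type $A$, and to every lattice in $Spin(4,4)$ or $Spin(5,3)$. Part (b) also gives cocompact lattices in $SL_3(\mathbb{R})$ with trivial congruence kernel. An example is obtained from $K = \Q(\sqrt{2})$, $L = \Q(\sqrt[4]{2})$ and $h = \langle 1,1,1 \rangle$.

For Chevalley groups over noetherian rings, A.~Rapinchuk and I.~Rapinchuk \cite{RR} proved centrality by using root subgroups to construct pairwise commuting lifts of all the local groups. The corresponding criterion over global fields is \cite[Theorem A]{PR3}. An anisotropic group has no root subgroups, and in \S\ref{S:C} we prove a criterion that asks for much less. It involves three places at a time, and requires only that one element of $\hG$ can be joined to its conjugates by a chain of three commutation relations. The proof is a count of centralizers, in the spirit of the work on commuting graphs by Brauer--Fowler \cite{BF} and Segev \cite{Seg}.

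For $SU_3(h)$ we build the chains from units of $L$ (\S\S\ref{S:V}--\ref{S:U}). Units and auxiliary primes play a similar role in Serre's treatment of $SL_2$, but here four linear forms have to take prime values simultaneously. This use of the Green--Tao--Ziegler theorem follows \cite{HSW}. In \S\ref{S:M} we pass to the types $D_4$ and $E_6$ by means of subgroups $SU_3(h)$, which are generated by a unipotent subgroup over a quadratic extension and its conjugate. The study of anisotropic groups by such pairs goes back to Weisfeiler \cite{W}.

Two recent preprints are used. The first is Kai's theorem on prime values of linear forms over number fields \cite{Kai}, stated below as Theorem \ref{T:Kai}. The second concerns the Margulis--Platonov conjecture. For a group that is isotropic at all nonarchimedean places, it reads:

\vskip1mm

\noindent (MP) \ {\it $G(K)$ has no proper noncentral normal subgroups.}

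\vskip1mm

\noindent This is classical for $SU_3(h)$ (see \cite[Ch.~IX]{PlR}), and it has been proved for all groups over number fields in \cite{OAI}. We need \cite{OAI} only in case (a).

\vskip2mm

\noindent {\bf Conventions and notations.} For a nonarchimedean place $v$, we write $\cO_v$ for the valuation ring of $K_v$, $\mathfrak{p}_v$ for the prime ideal of $K$, and $q_v$ for the order of the residue field. If $W$ is a finite set of places outside $S$, then $G_W = \prod_{v \in W} G(K_v)$, so that $G(\A_S) = G_W \times G(\A_{S \cup W})$. We regard $G(K)$ as a dense subgroup of $\hG$. The map $\pi$ is closed because $C$ is compact. For a quadratic extension $L/K$, we let $\sigma$ be the nontrivial automorphism, $\Nm$ the norm, $T$ the torus of elements of norm one, and $L_v = L \otimes_K K_v$.

\section{Chains of commuting elements and centrality}\label{S:C}

In this section, $\mathrm{rk}_S\, G > 0$, the group $G$ is isotropic at every nonarchimedean place, and (MP) holds. We will use three known facts. In the first two, $D \subset C$ is a closed normal subgroup of $\hG$.

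\vskip1mm

\noindent (F1) If $C/D$ is central in $\hG/D$, then it is finite (\cite{PR1}; see also the proof of \cite[Theorem 3.1(i)]{PR3}).

\vskip1mm

\noindent (F2) Suppose that for all but finitely many $v \notin S$, the image in $G(\A_S)$ of the centralizer of $C/D$ in $\hG/D$ contains $G(K_v)$. Then $C/D$ is central (\cite[Proposition 2.5 and Theorem 4.3]{PR3}).

\vskip1mm

\noindent (F3) For $v \notin S$, the group $G(K_v)$ is perfect and has no proper noncentral normal subgroups. Consequently, in any central extension of $G(\A_S)$, the preimages of $G(K_v)$ and $G(\A_{S \cup \{v\}})$ commute, since the commutator pairing between them is bimultiplicative.

\vskip1mm

The criterion is the following condition.

\vskip2mm

\noindent (Ch) {\it There is a constant $p_*$ with the following property. Let $W = \{v_0, v_1, v_2\}$ consist of places outside $S$ with distinct residue characteristics $p_0, p_1, p_2 > p_*$, and let $\cU$ be a compact open subgroup of $G(\A_{S \cup W})$. Then there are elements $t_i \in G(K_{v_i})$ of infinite order, each contained in a compact subgroup, such that for every neighborhood $\cB$ of $1$ in $G_W$ one can find $a_0 \in \hG$ and a neighborhood $\cN$ of $1$ in $G(\A_S)$ satisfying the following. For each $\gamma \in G(K) \cap \cN$ there exist $a_1, a_2 \in \hG$ with
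\begin{equation}\label{E:near}
\pi(a_i) \in t_i \cB \times \cU \qquad (i = 0,1,2)
\end{equation}
and}
\begin{equation}\label{E:chain}
[a_0, a_1] = [a_1, a_2] = [a_2, \gamma a_0 \gamma^{-1}] = 1 .
\end{equation}

\vskip1mm

\begin{thm}\label{T:crit}
If {\rm (Ch)} holds, then $C$ is central.
\end{thm}

Let $C_0$ be the closure of $[C, \hG]$. We must show that $C_0 = 1$. Put $\tG = \hG/C_0$. By (F1), this is a central extension of $G(\A_S)$ by a finite group $Z$, whose order we denote by $n$.

For $v \notin S$, let $\tG_v$ be the closure of the commutator subgroup of the preimage of $G(K_v)$ in $\tG$. By (F3), the group $\tG_v$ is normal in $\tG$, maps onto $G(K_v)$, and commutes with the preimage of $G(\A_{S \cup \{v\}})$. A closed normal subgroup of $\tG_v$ either has central image in $G(K_v)$ or maps onto $G(K_v)$. In the second case it contains all commutators. Hence
\begin{equation}\label{E:simple}
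\text{every proper closed normal subgroup of $\tG_v$ is finite.}
\end{equation}

\begin{lemma}\label{L:many}
Let $D$ be a closed normal subgroup of $\hG$ properly contained in $C_0$. Then for infinitely many $v \notin S$, the image in $G(\A_S)$ of the centralizer of $C_0/D$ in $\hG/D$ does not contain $G(K_v)$.
\end{lemma}

\begin{proof}
Suppose that this image contains $G(K_v)$. The elements of the centralizer act trivially on both $C_0/D$ and $C/C_0$. Automorphisms of a group that are trivial on a normal subgroup and on the quotient commute with each other. So commutators of these elements centralize $C/D$. Since $G(K_v)$ is perfect, it lies in the image of the centralizer of $C/D$. If this happened for almost all $v$, then $C/D$ would be central by (F2), and we would have $C_0 \subset D$.
\end{proof}

Next we transfer (Ch) to $\tG$. Let $W$ be as in (Ch). Choose compact open pro-$p_i$ subgroups $N_i \subset \tG_{v_i}$ with $N_i \cap Z = 1$. Let $\tU$ be any compact open subgroup of the preimage of $G(\A_{S \cup W})$ with $\tU \cap Z = 1$. Then $N = N_0 N_1 N_2$ is a direct product, and $N \times \tU$ is an open subgroup of $\tG$ that maps injectively to $G(\A_S)$.

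\begin{lemma}\label{L:norm}
Assume {\rm (Ch)}. There are elements $\tau_i \in N_i$ of infinite order with the following property. For every open normal subgroup $O$ of $N$, there exist $a_0 \in \hG$ and an open subgroup $\widehat{O} \supset C_0$ of $\hG$, with image in $O\tU$, such that for each $\gamma \in G(K) \cap \widehat{O}$ the relations \eqref{E:chain} hold for some $a_1, a_2 \in \hG$, and the image of $a_i$ in $\tG$ lies in $\tau_i O \tU$ for $i = 0,1,2$.
\end{lemma}

\begin{proof}
Apply (Ch) to the image $\cU$ of $\tU$. Choose $e \geq 1$ such that each $t_i^e$ is the image of an element $\tau_i' \in N_i$, and put $\tau_i = (\tau_i')^n$. If $\cB$ is small enough, then \eqref{E:near} shows that the image of $a_i^e$ in $\tG$ lies in $Z \tau_i' O \tU$. Hence the image of $a_i^{en}$ lies in $\tau_i O \tU$. Replacing each $a_i$ by $a_i^{en}$ preserves \eqref{E:chain}. For $\widehat{O}$ we take the preimage of an open subgroup of $O\tU$ whose image lies in $\cN$.
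\end{proof}

\noindent {\it Proof of Theorem \ref{T:crit}.} Suppose that $C_0 \neq 1$, and choose an open normal subgroup $R$ of $C_0$ such that $F = C_0/R$ is simple. There is an open subgroup of $\hG$ that normalizes $R$ and acts trivially on $F$, since $C_0$ is a closed normal subgroup of a profinite open subgroup of $\hG$.

\vskip1mm

{\it Case 1: $F$ is nonabelian.} Let $I$ be the set of $\hG$-conjugates of $R$, and let $D$ be their intersection. Then $C_0/D = \prod_{R' \in I} C_0/R'$, and $\tG$ acts transitively on $I$ with open stabilizers.

Suppose that $\tG_v$ fixes $R$. Being normal, it then fixes every $R' \in I$. The resulting homomorphisms $\tG_v \to \mathrm{Out}(C_0/R')$ have open kernels, so they are trivial by \eqref{E:simple}. Thus the elements of $\hG$ above $\tG_v$ act on $C_0/D$ by inner automorphisms, and $G(K_v)$ lies in the image of the centralizer of $C_0/D$. By Lemma \ref{L:many}, there are therefore infinitely many $v$ for which $\tG_v$ moves $R$, and hence moves every point of $I$. Choose three such places to form a set $W$ as in (Ch). Take $\tU$ so small that its preimage in $\hG$ normalizes $R$ and acts on $C_0/R$ by inner automorphisms. Let $\tau_i$ be as in Lemma \ref{L:norm}.

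By \eqref{E:simple}, the element $\tau_i^{12}$ acts nontrivially on every $\tG_{v_i}$-orbit in $I$. So each such orbit contains a point whose $\tau_i$-cycle has length at least $5$. Moving a point by $\tG_{v_j}$ with $j \neq i$ does not change the length of its $\tau_i$-cycle. We can thus find $g \in \tG_{v_0} \tG_{v_1} \tG_{v_2}$ such that the cycles of $\tau_0$, $\tau_1$ and $\tau_2$ through $gR$ all have length at least $5$.

Let $\Omega$ be the orbit of $gR$ under the abelian group $\langle \tau_0, \tau_1, \tau_2 \rangle$. It is finite, and all cycles of each $\tau_i$ on $\Omega$ have length at least $5$. Put
$$
P = \prod_{R' \in \Omega} C_0/R', \qquad B = |F|^{|\Omega|/5} .
$$
Then $P$ is a quotient of $C_0$ of order $B^5$, and we identify it with its group of inner automorphisms. Since $\tU$ commutes with the $\tG_{v_i}$, its preimage acts on $P$ by inner automorphisms. Choose $O$ so small that the same is true of the preimage of $O\tU$, and apply Lemma \ref{L:norm}.

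For $\gamma \in G(K) \cap \widehat{O}$, let $\alpha_0, \alpha_1, \alpha_2, \alpha_3$ be the automorphisms of $P$ induced by $a_0$, $a_1$, $a_2$ and $\gamma a_0 \gamma^{-1}$. Each $\alpha_i$ lies in a coset of $P$ in $\mathrm{Aut}(P)$ that does not depend on $\gamma$, and it permutes the factors of $P$ in cycles of length at least $5$. Its centralizer in $P$ therefore has order at most $B$. The elements of a given coset of $P$ that commute with $\alpha_i$ form a coset of this centralizer, if there are any. By \eqref{E:chain}, there are thus at most $B$ possibilities for $\alpha_{i+1}$ once $\alpha_i$ is given. As $\alpha_0$ is fixed, $\alpha_3$ takes at most $B^3$ values.

On the other hand, $G(K) \cap \widehat{O}$ is dense in $\widehat{O} \supset C_0$, so its elements induce all inner automorphisms of $P$. Hence $\alpha_3$ runs through all the $P$-conjugates of $\alpha_0$. There are at least $B^5/B = B^4$ of these, a contradiction.

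\vskip1mm

{\it Case 2: $F$ has prime order $\ell$.} Let $X$ be the discrete $\tG$-module of continuous homomorphisms $C_0 \to \F_\ell$, and fix a nonzero $\chi \in X$. If $\tG_v$ fixes a nonzero element of $X$, then it acts trivially on the submodule generated by this element, and so on the dual quotient of $C_0$. By Lemma \ref{L:many}, every nonzero element of $X$ is therefore moved by $\tG_v$ for infinitely many $v$. Using this three times, we find a set $W$ as in (Ch), with all $p_i \neq \ell$, and elements $g_i \in \tG_{v_i}$ such that
\begin{equation}\label{E:triple}
(g_0 - 1)(g_1 - 1)(g_2 - 1) \chi \neq 0 .
\end{equation}
Take $\tU$ so small that it fixes $\chi$, and let $\tau_i$ be as in Lemma \ref{L:norm}. Let $X_0$ be the module generated by $\chi$ under $\tG_{v_0} \tG_{v_1} \tG_{v_2}$. Then $\tU$ acts trivially on $X_0$.

We claim that $(\tau_0 - 1)(\tau_1 - 1)(\tau_2 - 1) X_0 \neq 0$. Otherwise $\tau_0$ acts trivially on the $\tG_{v_0}$-module $(\tau_1 - 1)(\tau_2 - 1) X_0$, and by \eqref{E:simple} so does $g_0$. Thus we may replace $\tau_0$ by $g_0$. In the same way we may then replace $\tau_1$ by $g_1$ and $\tau_2$ by $g_2$, which contradicts \eqref{E:triple}.

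Let $X_1$ be the module generated under $\langle \tau_0, \tau_1, \tau_2 \rangle$ by a nonzero element of this subspace. It is finite. Each $\tau_i$ acts on the vectors of $X_0$ with finite order prime to $\ell$, so it has no nonzero fixed vector in $(\tau_i - 1) X_0$, which contains $X_1$. The same is then true for its action on the dual $P$ of $X_1$, and $P$ is a nontrivial quotient of $C_0$.

Choose $O$ acting trivially on $X_1$. Put $N' = \langle \tau_0, \tau_1, \tau_2 \rangle O$ and $H = N' \times \tU$, and let $\widehat{H}$ be the preimage of $H$ in $\hG$. Dividing $\widehat{H}$ by the kernel of $C_0 \to P$ gives an extension of $H$ by $P$. The normal subgroup $N'$ has order prime to $\ell$ and $P^{N'} = 0$. Hence $H^2(H, P) = 0$, and the extension splits. So $\widehat{H}$ acts continuously on $P$ by affine transformations, with $C_0$ acting by translations.

Now apply Lemma \ref{L:norm}. Each of the elements $a_0$, $a_1$, $a_2$, $\gamma a_0 \gamma^{-1}$ has one of the $\tau_i$ as its linear part, so it has exactly one fixed point. By \eqref{E:chain} these four points coincide. Thus every $\gamma \in G(K) \cap \widehat{O}$ fixes the fixed point of $a_0$. By density so does $C_0$, which is absurd. \hfill $\Box$

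\section{Orthogonal vectors with controlled reduction}\label{S:V}

Let $h$ be an anisotropic hermitian form on $L^3$, where $L/K$ is a quadratic extension, and let $e_0, e_1, e_2$ be an orthogonal basis. We write $h(w) = h(w,w)$. By the Hasse--Minkowski theorem, $h$ is definite at some real place of $K$. In particular, $L/K$ is ramified at that place. For a nonarchimedean place $v$, let $\Lambda_v$ be the span of $e_0, e_1, e_2$ over the ring of integers of $L_v$.

Fix distinct primes $p_1, p_2 \geq 7$ that are unramified in $L$ and do not lie below $S$. Call a nonarchimedean place $v$ {\it admissible} if $q_v \not\equiv 0, \pm 1 \pmod{p_i}$ for $i = 1, 2$. Fix also a finite set $V$ of places, disjoint from $S$ and containing all places above $p_1$ and $p_2$, such that for every $v \notin S \cup V$:
\begin{equation}\label{E:V}
\text{$v$ is unramified in $L$, \ the $h(e_i)$ are units at $v$, \ and $q_v \geq 5$.}
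\end{equation}
For such $v$, we say that a vector $w$ is {\it unimodular at $v$} if $L_v w$ is generated by a vector $w' \in \Lambda_v$ with $h(w') \in \cO_v^\times$.

\begin{prop}\label{P:vec}
For $v \in V$, let $\cW_v$ be an open subset of $e_0^\perp \otimes_K K_v$ that contains $e_1$ and is stable under $L_v^\times$. Let $w \in L^3$ be a vector with $h(w) = h(e_0)$ and $h(w, e_0) \neq 0$ that lies in $\Lambda_v$ for all $v \notin S \cup V$. Then there are nonzero vectors $w_1, w_2 \in L^3$ such that

\noindent {\rm (1)} $e_0 \perp w_1$, $w_1 \perp w_2$, $w_2 \perp w$, and $w_1 \in \cW_v$ for all $v \in V$;

\noindent {\rm (2)} $w_1$ and $w_2$ are unimodular at every $v \notin S \cup V$ that is not admissible.
\end{prop}

The proof uses the following result, which is Theorem 1.1 of \cite{Kai} together with the refinement concerning signs described after it.

\begin{thm}[Kai]\label{T:Kai}
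Let $\psi_1, \dots, \psi_r \in \cO_K[X,Y]$ be polynomials of degree $1$ whose linear parts are pairwise linearly independent over $K$. Assume that no prime ideal divides all the values of $\psi_1 \cdots \psi_r$ on $\cO_K^2$. Then there are infinitely many points of $\cO_K^2$ at which all the $\psi_j$ take prime elements as values. One may moreover prescribe the signs of these values at the real places, provided that the linear parts take these signs on a nonempty open set.
\end{thm}

We also need to solve norm equations with only admissible denominators.

\begin{lemma}\label{L:normeq}
Let $\Sigma$ be a finite set of nonarchimedean places that contains those ramified in $L$ and those above $p_1$ and $p_2$. Let $x_v \in L_v^\times$ for $v \in \Sigma$. Suppose that $\xi \in K^\times$ is totally positive, is sufficiently close to $\Nm x_v$ for all $v \in \Sigma$, and is a unit outside $\Sigma$ except at one place, where it has valuation $1$. Then $\xi = \Nm x$ for some $x \in L$ that is close to $x_v$ for all $v \in \Sigma$ and is integral outside $\Sigma$, except possibly at one admissible place.
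\end{lemma}

\begin{proof}
The element $\xi$ is a local norm at all places but possibly one. By Hilbert reciprocity and the Hasse norm theorem, $\xi = \Nm x_0$ with $x_0 \in L$. The part of the divisor of $x_0$ outside $\Sigma$ has the form $\mathfrak{P}\, \mathfrak{a} / \sigma \mathfrak{a}$, with $\mathfrak{P}$ a prime ideal. For $v \in \Sigma$, write $\xi = \Nm(x_v r_v)$ with $r_v$ close to $1$. By Hilbert's Theorem 90, $x_v r_v / x_0 = z_v / \sigma z_v$ for some $z_v \in L_v^\times$.

By Dirichlet's theorem for ray classes, there is $z \in L^\times$, arbitrarily close to $z_v$ for $v \in \Sigma$, whose divisor outside $\Sigma$ is $\mathfrak{a}^{-1} \mathfrak{Q}$ for a prime $\mathfrak{Q}$ of degree one. Then $x = x_0 z / \sigma z$ has norm $\xi$ and is close to the $x_v$. Its divisor outside $\Sigma$ is $\mathfrak{P} \mathfrak{Q} / \sigma \mathfrak{Q}$.

Up to sign, the absolute norm of $\mathfrak{Q}$ modulo $p_i$ is determined by $\mathfrak{a}$ and the $z_v$. We are free to multiply $z_v$, for one place $v$ above $p_i$, by a unit of $K_v$. Since $p_i$ is unramified, this multiplies the residue by an arbitrary nonzero square in $\F_{p_i}$. There are at least three such squares, so we can arrange that the residue is not $\pm 1$. Then the place of $K$ below $\mathfrak{Q}$ is admissible.
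\end{proof}

\noindent {\it Proof of Proposition \ref{P:vec}.} If $w \in L e_0$, take $w_1 = e_1$ and $w_2 = e_2$. Otherwise write $w = c e_0 + f$ with $c \neq 0$ and $0 \neq f \in e_0^\perp$, and let $g \neq 0$ be orthogonal to $e_0$ and $f$. Put $a = h(f)$ and $b = h(g)$. These are nonzero, and $a = h(e_0)(1 - \Nm c)$. We look for $w_1$ in the form $xf + yg$, and we let $w_2$ span the orthogonal complement of $w_1$ and $w$.

Let $\Delta(w_1)$ be the Gram determinant of the pair $w_1, w$. With $\xi = \Nm x$ and $\eta = \Nm y$, we have
$$
h(w_1) = a \xi + b \eta, \qquad \Delta(w_1) = h(e_0)\, h(w_1) - a^2 \xi = h(e_0) \bigl( a \Nm(c)\, \xi + b \eta \bigr).
$$
Since $\Nm c \neq 0, 1$, the linear forms
$$
\ell_1 = a \xi + b \eta, \qquad \ell_2 = a \Nm(c)\, \xi + b \eta, \qquad \ell_3 = \xi, \qquad \ell_4 = \eta
$$
are pairwise independent. Note that for $v \notin S \cup V$:
\begin{equation}\label{E:good}
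\text{if $w_1 \in \Lambda_v$ and $h(w_1), \Delta(w_1) \in \cO_v^\times$, then $w_1$ and $w_2$ are unimodular at $v$.}
\end{equation}
Indeed, $w_1$ and $w$ then span a unimodular sublattice of $\Lambda_v$, and its orthogonal complement is unimodular as well.

\vskip1mm

{\it Local data.} Let $\Sigma_0$ be a finite set of nonarchimedean places that contains $V$ and the nonarchimedean places of $S$. We take it so large that for $v \notin \Sigma_0$ we have $f, g \in \Lambda_v$, and $a$, $b$, $\Nm c$ and $1 - \Nm c$ are units at $v$.

Let $v \in \Sigma_0 \setminus (S \cup V)$. The reductions of $h$ and $\Delta$ on $\Lambda_v \cap e_0^\perp$ are quadratic forms in four variables over the residue field. The first is nondegenerate. The second differs from a nonzero multiple of the first by the norm of a linear function, which is a degenerate form, so it is nonzero. Since $q_v \geq 5$, their product takes a nonzero value. Hence the vectors of $e_0^\perp \otimes K_v$ that satisfy the hypothesis of \eqref{E:good} form a nonempty open set. Let $\cW_v$ consist of their multiples by $L_v^\times$. For $v \in \Sigma_0 \cap S$, let $\cW_v$ be the whole space $e_0^\perp \otimes K_v$.

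For every $v \in \Sigma_0$ we can now choose integral $x_v, y_v \in L_v^\times$ such that $x_v f + y_v g \in \cW_v$ and all four forms $\ell_j$ are nonzero at $(\xi_v, \eta_v) := (\Nm x_v, \Nm y_v)$. Put
$$
\mathfrak{a}_j = \prod_{v \in \Sigma_0} \mathfrak{p}_v^{\,\mathrm{ord}_v\, \ell_j(\xi_v, \eta_v)} .
$$
The Hilbert class field of $K$, the field $L$ and the field $K(\mu_{p_1 p_2})$ are linearly disjoint over $K$, and the last has Galois group $(\Z/p_1 p_2 \Z)^\times$. This is because $L/K$ is ramified at a real place and $p_1, p_2$ are unramified in $L$. By Chebotarev's theorem there are distinct places $u_1, \dots, u_4 \notin \Sigma_0$, split in $L$, such that $q_{u_j} \equiv 2 \pmod{p_1 p_2}$ and $\mathfrak{a}_j \mathfrak{p}_{u_j}$ is principal, say with generator $c_j$. The places $u_j$ are admissible. For $v = u_j$, choose integral $x_v, y_v \in L_v^\times$ so that at $(\xi_v, \eta_v) = (\Nm x_v, \Nm y_v)$ the form $\ell_j$ has valuation $1$ and the other three forms are units. Put $\Sigma = \Sigma_0 \cup \{u_1, \dots, u_4\}$. Then $\ell_j(\xi_v, \eta_v)/c_j$ is a unit for all $v \in \Sigma$ and all $j$.

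We make one more adjustment. For $p \in \{p_1, p_2\}$ and $j = 1, 2$, let $r_j \in \F_p^\times$ be the residue of
$$
\prod_{v \mid p} \mathrm{N}_{K_v/\Q_p} \bigl( \ell_j(\xi_v, \eta_v)/c_j \bigr).
$$
Multiply both $x_v$ and $y_v$, for one place $v$ above $p$, by the same unit of $L_v$. This preserves the earlier conditions, and it multiplies $r_1$ and $r_2$ by a common factor, which can be any element of $\F_p^\times$. As $p - 1 > 4$, we may assume that $r_1, r_2 \neq \pm 1$.

\vskip1mm

{\it Global solution.} Choose $\xi_0, \eta_0 \in \cO_K$ very close to $\xi_v, \eta_v$ for all $v \in \Sigma$. Choose $m \in \cO_K$ that is a unit outside $\Sigma$ and is highly divisible by all primes in $\Sigma$. The polynomials
$$
\psi_j(X,Y) = c_j^{-1} \ell_j(\xi_0 + mX, \eta_0 + mY)
$$
have coefficients in $\cO_K$, and their values are units at all $v \in \Sigma$. At a place $v \notin \Sigma$ they have no fixed divisor, since four lines do not cover a plane over a field with at least five elements. By Theorem \ref{T:Kai}, there are totally positive $\xi, \eta \in \cO_K$, close to $\xi_v, \eta_v$ for $v \in \Sigma$, such that each $\varpi_j = \ell_j(\xi, \eta)/c_j$ is a prime element. For $j = 1, 2$, the absolute norm of $\varpi_j$ is congruent to $\pm r_j$ modulo $p$. So the places of $\varpi_1$ and $\varpi_2$ are admissible.

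Lemma \ref{L:normeq} gives $x, y \in L$ with $\Nm x = \xi$ and $\Nm y = \eta$. They are close to $x_v, y_v$ for $v \in \Sigma$, and integral at all non-admissible places outside $\Sigma$. Put $w_1 = xf + yg$. Then $w_1 \in \cW_v$ for all $v \in \Sigma_0$. This proves (1), and also (2) for $v \in \Sigma_0$. Any other non-admissible place $v$ lies outside $\Sigma$. There $w_1 \in \Lambda_v$, and $\ell_1(\xi, \eta)$ and $\ell_2(\xi, \eta)$ are units, so (2) follows from \eqref{E:good}. \hfill $\Box$

\section{Special unitary groups in three variables}\label{S:U}

\begin{thm}\label{T:SU}
Let $G = SU_3(h)$, where $h$ is an anisotropic hermitian form over a quadratic extension $L/K$ in which some place of $S$ splits. Then $C^S(G)$ is central.
\end{thm}

\begin{proof}
The standing assumptions of \S\ref{S:C} hold, so it is enough to verify (Ch). We keep the notations of \S\ref{S:V}, and let $G(\cO_v)$ be the stabilizer of $\Lambda_v$. Take $p_* \geq 7$ larger than all primes that ramify in $L$ or lie below $S$.

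For a nonzero vector $w \in L^3$, define a $K$-homomorphism $\lambda_w \colon T \to G$ by letting $\lambda_w(z)$ act as $z^{-2}$ on $Lw$ and as $z$ on $w^\perp$. If $w \perp w'$, then the images of $\lambda_w$ and $\lambda_{w'}$ commute. If $w$ is unimodular at $v$, then $\lambda_w(T(\cO_v)) \subset G(\cO_v)$.

Since a place of $S$ splits in $L$, the unit theorem provides an element $\varepsilon \in T(\cO_S)$ of infinite order. Some power of $\lambda_w(\varepsilon)$ lies in $\Gamma$. So $\lambda_w(\varepsilon)$ topologically generates a profinite subgroup of $\hG$, and $\lambda_w(\varepsilon)^\nu \in \hG$ is defined for every $\nu \in \widehat{\Z}$. Its image under $\pi$ is $\lambda_w(\varepsilon^\nu)$, where $\varepsilon^\nu \in \prod_{v \notin S} T(\cO_v)$.

Let $W$ and $\cU$ be given as in (Ch). Choose a set $V \supset W$ as in \S\ref{S:V}, so large that after shrinking $\cU$ we have
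$$
\cU = \prod_{v \in V \setminus W} \cU_v \times \prod_{v \notin S \cup V} G(\cO_v).
$$
For $i = 0,1,2$, let $\nu_i \in \widehat{\Z}$ have component $p_i^k$ in $\Z_{p_i}$ and all other components zero, where $k$ is to be chosen. Put $z_i = \varepsilon^{\nu_i}$. The components $z_{i,v}$ have the following properties.

\vskip1mm

\noindent (i) The component $z_{i,v_i}$ has infinite order, because $\varepsilon$ has infinite order and $T(\cO_{v_i})$ is virtually pro-$p_i$.

\noindent (ii) For large $k$, we have $z_{i,v} = 1$ for all $v \in V$ not above $p_i$, since the pro-$p_i$ part of $T(\cO_v)$ is then finite. For large $k$ we also have $\lambda_{e_i}(z_{i,v}) \in \cU_v$ for all $v \in V \setminus W$. We fix such a $k$.

\noindent (iii) If $i \in \{1,2\}$ and $v \notin S \cup V$ is admissible, then $z_{i,v} = 1$. Indeed, $T(\cO_v)$ is an extension of a group of order $q_v \pm 1$ by a pro-$p$ group, where $p$ divides $q_v$. So its order is prime to $p_i$.

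\vskip1mm

Put $t_i = \lambda_{e_i}(z_{i,v_i})$ and $a_0 = \lambda_{e_0}(\varepsilon)^{\nu_0}$. By (ii), we have $\pi(a_0) \in \{t_0\} \times \cU$.

Let $\cB$ be given. Suppose that $\gamma$ is close to $1$ and $w_1$ is close to $e_1$ at the places of $V$. Then the line $L w_2$ orthogonal to $w_1$ and $\gamma e_0$ is close to $L e_2$ at these places. By (ii) and continuity, we can therefore choose sets $\cW_v$ as in Proposition \ref{P:vec}, and a neighborhood $\cN$ of $1$ in $G(\A_S)$, with the following properties. For $\gamma \in G(K) \cap \cN$, the vector $w = \gamma e_0$ satisfies the hypotheses of that proposition. Moreover, for any $w_1, w_2$ satisfying its conclusion (1), the $V$-component of $\lambda_{w_i}(z_i)$ lies in $t_i \cB \times \prod_{v \in V \setminus W} \cU_v$ for $i = 1, 2$.

Given such a $\gamma$, take $w_1, w_2$ from Proposition \ref{P:vec}, and put $a_i = \lambda_{w_i}(\varepsilon)^{\nu_i}$ for $i = 1, 2$. Let $v \notin S \cup V$. If $v$ is admissible, then the $v$-component of $\pi(a_i)$ is trivial by (iii). If not, then $w_i$ is unimodular at $v$, and this component lies in $G(\cO_v)$. This proves \eqref{E:near}. Finally, $\gamma a_0 \gamma^{-1} = \lambda_w(\varepsilon)^{\nu_0}$, and consecutive vectors in the sequence $e_0, w_1, w_2, w$ are orthogonal. This proves \eqref{E:chain}.
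\end{proof}

\section{Proof of the main theorem}\label{S:M}

By Raghunathan's theorem we may assume that $G$ is $K$-anisotropic. Centrality in case (b) is then Theorem \ref{T:SU}. So let $G$ be of type $D_4$ or $E_6$ and quasi-split at $v_* \in S$. The standing assumptions of \S\ref{S:C} hold by \cite{OAI}, and we will again verify (Ch).

We begin with some root data over $\overline{K}$. Fix a maximal torus and a Borel subgroup containing it. Let $\alpha$ be the highest root, let $\delta$ be the unique simple root not orthogonal to $\alpha$, and put $\beta = \alpha - \delta$. The roots $\pm \alpha, \pm \beta, \pm \delta$ form a subsystem of type $A_2$, and their root subgroups generate a group isomorphic to $SL_3$. The commutative groups $U_\alpha$ and $Y = U_\alpha U_\beta$ depend only on the Borel subgroup. Their normalizers are the standard parabolic subgroups obtained by omitting the node $\delta$ and the neighbors of $\delta$, respectively.

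Let $\Theta$ consist of $\delta$ and its neighbors. Thus $\Theta$ is the whole diagram for $D_4$, and $\Theta = \{\alpha_2, \alpha_4\}$ for $E_6$ in the numbering of Bourbaki. A parabolic subgroup has {\it cotype $\Theta$} if it is conjugate to the standard one obtained by omitting $\Theta$.

\begin{lemma}\label{L:L}
There is a quadratic extension $L/K$, split at $v_*$, such that $G$ has a parabolic $L$-subgroup $P$ of cotype $\Theta$.
\end{lemma}

\begin{proof}
Varieties of parabolic subgroups satisfy the Hasse principle \cite{Ha}. So it suffices to find $L$ such that a subgroup of this kind exists over all completions of $L$. We require $L$ to split at $v_*$ and to be complex at all real places other than $v_*$. For $E_6$ nothing more is needed, since $\alpha_2$ and $\alpha_4$ are distinguished in every index of type $E_6$ over a $p$-adic field \cite{Ti}.

For $D_4$, consider one of the finitely many nonarchimedean places $v$ at which $G$ is not quasi-split. Over a $p$-adic field, $G$ is quasi-split if and only if its Tits class vanishes. This class is an element of order at most $2$ in the Brauer group of the cubic \'etale $K_v$-algebra $E_v$ attached to the Dynkin diagram. It is killed by every quadratic field extension of $K_v$ that does not embed in a factor of $E_v$. There are at least three quadratic extensions of $K_v$, and at most one of them embeds. We prescribe $L_v$ to be one of the others. These finitely many local conditions are met by a quadratic field extension $L/K$.
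\end{proof}

Fix such an $L$. Call an $L$-subgroup of $G$ a {\it point} if it is conjugate over $\overline{K}$ to $U_\alpha$, and a {\it line} if it is conjugate over $\overline{K}$ to $Y$. Since $U_\alpha$ and $Y$ depend only on a Borel subgroup, both notions are preserved by $\sigma$. The opposite Borel subgroup gives $U_{-\alpha}$ and $Y^- = U_{-\alpha} U_{-\beta}$, so these groups are conjugate to $U_\alpha$ and $Y$.

\begin{lemma}\label{L:geom}
{\rm (1)} If $Q$ is a parabolic $L$-subgroup of $G$, then $Q$ and $\sigma Q$ are opposite.

\noindent {\rm (2)} If $U$ is a point, then $A(U) = \langle U, \sigma U \rangle$ is a $K$-subgroup that is isomorphic to $SL_2$ over $L$. The coroot attached to the pair $(U, \sigma U)$ descends to a $K$-homomorphism $\lambda_U \colon T \to A(U)$.

\noindent {\rm (3)} If $Y'$ is a line, then $J(Y') = \langle Y', \sigma Y' \rangle$ is $K$-isomorphic to $SU_3(h)$ for an anisotropic hermitian form $h$ over $L$.
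\end{lemma}

\begin{proof}
(1) The group $Q \cap \sigma Q$ is defined over $K$. Its unipotent radical is trivial because $G$ is anisotropic and $K$ has characteristic zero. Two parabolic subgroups with reductive intersection are opposite.

(2), (3) A point or a line is determined by its normalizer, which is parabolic. By (1), the pair $(U, \sigma U)$ is therefore conjugate over $\overline{K}$ to $(U_\alpha, U_{-\alpha})$, and the pair $(Y', \sigma Y')$ is conjugate to $(Y, Y^-)$. So $A(U)$ and $J(Y')$ are $K$-forms of $SL_2$ and $SL_3$. The first is isotropic, hence split, over $L$. The coroot is defined over $L$ and is inverted by $\sigma$, so it descends to $T$.

The group $J(Y')$ has a maximal parabolic $L$-subgroup with unipotent radical $Y'$, so it is split over $L$. An inner form of $SL_3$ that splits over a quadratic extension is split, whereas $J(Y')$ is $K$-anisotropic. Hence it is an outer form split by $L$, that is, the special unitary group of a hermitian form over $L$.
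\end{proof}

For a $K$-subgroup $H$ of $G$, let $\check{H}$ denote the closure of $H(K)$ in $\hG$. The groups $A(U)$ and $J(Y')$ are simply connected and split at $v_*$. By strong approximation, $\pi$ maps $\check{H}$ onto $H(\A_S)$ when $H$ is one of them.

\begin{lemma}\label{L:comm}
Let $J = J(Y')$ for a line $Y'$, and let $v \neq v'$ be places outside $S$. If $a, a' \in \check{J}$ satisfy $\pi(a) \in J(K_v)$ and $\pi(a') \in J(K_{v'})$, then $a$ and $a'$ commute.
\end{lemma}

\begin{proof}
The closure of $\Gamma$ is an open subgroup of $\hG$ containing $C$. It meets $\check{J}$ in the closure of $J(K) \cap \Gamma$, which is the image of the profinite completion of this $S$-arithmetic subgroup of $J$. It follows that $\check{J} \cap C$ is the image of $C^S(J)$. By Lemma \ref{L:geom}(3) and Theorem \ref{T:SU}, this image is centralized by $J(K)$. So $\check{J}$ is a central extension of $J(\A_S)$, and we apply (F3) to $J$.
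\end{proof}

\noindent {\it Conclusion of the proof of the Main Theorem.} Let $P$ be as in Lemma \ref{L:L}. Choose the maximal torus inside $P \cap \sigma P$ and the Borel subgroup inside $P$. The groups $U_\alpha$ and $Y$ are normal in $P$, so they are the same for all Borel subgroups of $P$. Hence they are defined over $L$. As $\sigma P$ is opposite to $P$, we have $\sigma U_\alpha = U_{-\alpha}$ and $\sigma Y = Y^-$.

The group $J(Y)$ has roots $\pm \alpha, \pm \beta, \pm \delta$. It is split over $L$, and $P$ and $\sigma P$ meet it in opposite Borel $L$-subgroups. So its six root subgroups are defined over $L$, and they are points. Consider four of them:
$$
U_0^\circ = U_{-\alpha}, \qquad U_1^\circ = U_{-\beta}, \qquad U_2^\circ = U_{\delta}, \qquad U_3^\circ = U_\alpha .
$$
Consecutive roots in this list make an angle of $60^\circ$. Thus each product $U_{i-1}^\circ U_i^\circ$ is conjugate in $J(Y)$ to $Y$ or to $Y^-$, and is a line.

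Let $W = \{v_0, v_1, v_2\}$ be any set of three places outside $S$. Choose $z_i \in T(\cO_{v_i})$ of infinite order, and put $t_i = \lambda_{U_i^\circ}(z_i) \in G(K_{v_i})$. Let $A_0 = A(U_{-\alpha}) = A(U_\alpha)$, and choose $a_0 \in \check{A}_0$ with $\pi(a_0) = t_0$.

Suppose that $\gamma \in G(K)$ is close to $1$ in $G_W$. Then $\gamma$ lies in the open cell $R_u(\sigma P) P$. So $\gamma = u p$ with $u \in R_u(\sigma P)(L)$ and $p \in P(L)$, and $u$ is close to $1$ at the places above $W$. Put
$$
U_i = u U_i^\circ u^{-1} \quad (0 \leq i \leq 3), \qquad Y_i = U_{i-1} U_i \quad (1 \leq i \leq 3).
$$
The $U_i$ are points and the $Y_i$ are lines. Since $\sigma P$ normalizes $U_{-\alpha}$ and $P$ normalizes $U_\alpha$, we have $U_0 = U_{-\alpha}$ and $U_3 = \gamma U_\alpha \gamma^{-1}$. As $\sigma \gamma = \gamma$, it follows that
$$
A(U_0) = A_0, \qquad A(U_3) = \gamma A_0 \gamma^{-1} .
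$$

For $i = 1, 2$, choose $a_i$ in the closure of $A(U_i)(K)$ in $\hG$ with $\pi(a_i) = \lambda_{U_i}(z_i) \in G(K_{v_i})$. The coroot depends algebraically on the pair of opposite root subgroups. Hence $\lambda_{U_i}(z_i)$ tends to $t_i$ as $\gamma$ tends to $1$ in $G_W$. So \eqref{E:near} holds for any given $\cU$ and $\cB$, once $\cN$ is small enough.

Put $a_3 = \gamma a_0 \gamma^{-1}$. For $i = 1, 2, 3$, the group $J(Y_i)$ contains $A(U_{i-1})$ and $A(U_i)$, so both $a_{i-1}$ and $a_i$ lie in the closure of $J(Y_i)(K)$. The elements $a_0, a_1, a_2, a_3$ lie over the places $v_0, v_1, v_2, v_0$, respectively. By Lemma \ref{L:comm}, consecutive ones commute, which is \eqref{E:chain}. Thus (Ch) holds, and $C$ is central by Theorem \ref{T:crit}.

In both cases (a) and (b), $C$ is now finite and dual to $M(S,G)$. By the main theorem of \cite{PR1}, the order of $M(S,G)$ divides the number of roots of unity in $K$. By the same theorem, $M(S,G)$ is trivial if $S$ contains a nonarchimedean place where $G$ is isotropic, or a real place $v$ for which $G(K_v)$ is not simply connected. Since $G$ is anisotropic, $K$ has a real place: in case (b) this was noted in \S\ref{S:V}, and in case (a) it follows from Lemma \ref{L:geom}(3). So $|C| \leq 2$. If $v_*$ is real, then $G(K_{v_*})$ is $SL_3(\mathbb{R})$ or a quasi-split group of type $D_4$ or $E_6$, and none of these is simply connected. Hence $C = 1$ unless $v_*$ is complex. \hfill $\Box$

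\vskip2mm

The Corollary follows at once. If $G$ is not of type $A$ and is quasi-split at a place of $S$, then $\mathrm{rk}_S\, G \geq 2$. The types $D_4$ and $E_6$ are covered by the Main Theorem, and the others by the results recalled in \S\ref{S:I}.

We close by indicating the limits of the method. It relies on the units of a quadratic extension that splits at a place of $S$. For a triality form over a totally real field, it therefore leaves open the case where $G$ is quasi-split at no place of $S$. In that case $S$ consists of real places with local group $Spin(8)$, $Spin(7,1)$ or $Spin(6,2)$, together with some of the finitely many nonarchimedean places where the Tits class is nontrivial. For a given $G$, only finitely many sets $S$ are excluded in this way. The method also says nothing about the norm one groups and unitary groups of division algebras of prime degree. In those groups, distinct maximal $K$-tori have no noncentral rational point in common, so rational elements cannot supply chains as in \eqref{E:chain}.

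\end{document}
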